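\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}

\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Path}{\operatorname{Path}}
\newcommand{\Pol}{{\mathcal P}}
\newcommand{\Res}{{\mathcal R}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}

\title{Weitzenb\"ock's theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13A50; 13N15; 14L24; 14R20}
\keywords{Hilbert's fourteenth problem; additive group; algebra of constants; Roberts' isomorphism; polarization; restitution; SAGBI bases}

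\begin{document}

\begin{abstract}
Let the additive group act linearly on a polynomial ring $R$ over a field $K$.
Weitzenb\"ock proved that the algebra of constants $R^\Delta$ is finitely generated when $K$ has characteristic $0$.
In positive characteristic this has been known only for special classes of actions.
Here we prove it for every linear action over every field.
After enlarging the ring of coefficients, we find a basis of the multi-linear constants consisting of products of linear ones, and we show that restitution is surjective.
We also show that $R^\Delta$ has a finite analogue of a SAGBI basis, and we give a condition under which its multi-linear constants are counted by paths in a graph.
As a consequence, Hilbert's fourteenth problem has a positive answer for all representations of a linear algebraic group whose unipotent radical has dimension at most one.
\end{abstract}

\maketitle
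\tableofcontents

\section{Introduction}\label{intro}

Let $K$ be a field of characteristic $p\ge 0$ and let $R=K[\xi_1,\dots,\xi_n]=\oplus_{d\ge0}R_d$ be a polynomial ring, graded by degree.
A \emph{linear action} of the additive group $\Ga$ on $R$ is a $K$-algebra homomorphism
$$\sigma_t=\sum_{i\ge0}t^i\Delta_i : R\longrightarrow R[t]$$
such that $\Delta_0$ is the identity, $\sigma_s\sigma_t=\sigma_{s+t}$ and $\Delta_i(R_1)\subseteq R_1$ for all $i$.
Its ring of invariants, or \emph{algebra of constants}, is
$$R^\Delta=\{h\in R\mid \Delta_i(h)=0\text{ for all }i\ge1\}.$$
If $p=0$ then $\Delta_i=\Delta_1^i/i!$ and $R^\Delta$ is the kernel of the Weitzenb\"ock derivation $\Delta_1$.
In this case $R^\Delta$ is finitely generated, by Weitzenb\"ock's Theorem \cite{We}.
In the usual proof, due to Seshadri \cite{S2}, the Jordan form of $\Delta_1$ is used to extend the action to $\SL_2$.
Roberts' isomorphism \cite{Ro} then identifies $R^\Delta$ with a ring of $\SL_2$-invariants.

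If $p>0$ there is no such normal form.
The operators $\Delta_1,\Delta_p,\Delta_{p^2},\dots$ on $R_1$ may be any commuting operators with zero $p$-th powers, almost all of them zero.
Seshadri's argument still applies to those actions which extend to $\SL_2$, but already the action $\xi\mapsto\xi$, $\eta\mapsto\eta+(t^p+t)\xi$ does not extend.
Fauntleroy \cite{F} proved finite generation when the fixed points form a hyperplane.
Dufresne and Maurischat \cite{DM} showed that the analogues in characteristic $p$ of three well known non-linear counterexamples have finitely generated invariants.
Whether Weitzenb\"ock's Theorem holds in characteristic $p$ has been a long-standing open case of Hilbert's fourteenth problem; see \cite{Fr} for background.
Here we show that it does hold.

We should point out that a preprint of Maguire \cite{Ma} announces linear counterexamples in positive characteristic.
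That claim is incompatible with our theorem.
We have not located the source of the disagreement, and so we give our proof in full detail.

Our argument resembles Wehlau's treatment \cite{W} of Jordan blocks of size $3$ in characteristic $0$, which builds on \cite{CSW}.
He finds a basis for the multi-linear constants made up of products, and then restitutes this basis to obtain generators.
In characteristic $p$ this plan fails as it stands, since a constant need not be the restitution of a multi-linear constant.
We show that it succeeds, for every action, once the coefficients are taken from the coordinate ring of $\SL_2$ rather than from $K$.
The paths by which Wehlau counts multi-linear constants return in \S\ref{graph}.

The argument may also be viewed geometrically.
A representation of $\Ga$ gives a vector bundle on $\SL_2/\Ga$, which is the punctured plane, and every such bundle extends across the puncture.
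This extension property is classical (see \cite{Ho}), and we believe that its use to explain the Jacobson--Morozov theorem in characteristic $0$ is folklore.
What we observe is that the extension commutes with restitution in every characteristic, and that this yields finite generation.

\section{Main Theorem}

\begin{theorem}[Main Theorem]\label{main}
Let $K$ be any field and let $\Ga$ act linearly on $R=K[\xi_1,\dots,\xi_n]$.
Then $R^\Delta$ is a finitely generated $K$-algebra.
If $K$ is algebraically closed, then $R^\Delta\cong S^{\SL_2(K)}$ for a polynomial ring $S$ in $n+2$ variables on which $\SL_2(K)$ acts rationally.
\end{theorem}

We do not claim that the action on $S$ is linear.

\begin{remark}\label{closure}
Since $R^\Delta$ is the kernel of a linear map, $(R\otimes\overline K)^\Delta=R^\Delta\otimes\overline K$.
If this algebra is finitely generated, then it is generated by finitely many elements of $R^\Delta$, and these generate $R^\Delta$ over $K$.
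Hence \emph{we assume from now on that $K$ is algebraically closed}.
\end{remark}

We write $G=\SL_2(K)$ and
$$u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad \tau_z=\begin{pmatrix}z&0\\0&z^{-1}\end{pmatrix}.$$
Unadorned tensor products are over $K$.

Our second theorem provides a substitute for the Jordan form.
Suppose each variable $\xi_j$ is given an integer \emph{weight} $\omega_j$, and let weights add under multiplication.
The \emph{lead form} of a non-zero polynomial is its non-zero component of least weight.

\begin{theorem}\label{lead}
There are a basis $\xi_1,\dots,\xi_n$ of $R_1$ and weights $\omega_1,\dots,\omega_n$ with the following properties.
\begin{enumerate}
\item Each $\Delta_i$ raises weights by at least $2i$.
Let $\Delta_i^0$ be the part which raises weights by exactly $2i$.
There is a linear action of $G$ on $R$ in which $u_t$ acts as $\sigma_t^0:=\sum t^i\Delta_i^0$ and $\tau_\lambda\xi_j=\lambda^{\omega_j}\xi_j$.
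\item The lead forms of the elements of $R^\Delta$ span a finitely generated subalgebra $L$ of $R^{\Delta^0}$.
\item Every element of $R^{\Delta^0}$ which is homogeneous for the weight has a power in $L$, and $R^{\Delta^0}$ is a finite $L$-module.
\end{enumerate}
\end{theorem}

We will use the following theorem of Nagata \cite{N} and Haboush \cite{Ha}; see also \cite[Ch.~3]{Ne}.

\begin{theorem}\label{nagata}
Let a reductive group $H$ act rationally on a finitely generated commutative $K$-algebra $C$.
Then $C^H$ is finitely generated.
If $C\to C'$ is an equivariant surjection of algebras, then every element of $(C')^H$ has a power in the image of $C^H$.
\end{theorem}

Here is an outline of the proof of the Main Theorem.
Let $\OO$ be the coordinate ring of $G$ and put $S=(\OO\otimes R)^\Delta$.
The group $G$ acts on $S$ and $S^G=R^\Delta$, so it is enough to show that $S$ is finitely generated.
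The elements of $S$ of degree $0$ in $R$ form a polynomial ring $A$ in two variables.
The main step, in \S\ref{linear}, is to show that the elements of degree $1$ form a free $A$-module, with a basis $E_1,\dots,E_n$.
In \S\ref{basis} we show that the products of the $E_j$ are a basis for the multi-linear constants and that their restitutions span $S$ over $A$.
The proof is completed in \S\ref{proof}, and does not depend on the sections which follow it.

\section{Polarization and Restitution}\label{pol}

By a \emph{module} we mean a finite dimensional rational $\Ga$-module.
We write $W^\Delta$ for the constants of a module $W$.
If $W=R_1$, then $W^{\otimes d}$ is the space of multi-linear polynomials in $d$ copies of the variables.
\emph{Restitution} and \emph{polarization} are the linear maps $\Res:W^{\otimes d}\to R_d$ and $\Pol:R_d\to W^{\otimes d}$ given by
$$\Res(w_1\otimes\dots\otimes w_d)=w_1\cdots w_d,\qquad
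\Pol(w_1\cdots w_d)=\sum_{\pi}w_{\pi(1)}\otimes\dots\otimes w_{\pi(d)},$$
where $\pi$ runs over all permutations.
Both commute with every linear substitution of the variables, and hence with $\sigma_t$.
Furthermore $\Res(\Pol(h))=d!\,h$.
So if $d!\ne0$ in $K$, every constant of degree $d$ is the restitution of a multi-linear constant.
For larger $d$ this is false.

\begin{example}
Let $p>0$ and $R=K[\xi,\eta,\xi',\eta']$, where $\xi$ and $\xi'$ are constants, $\sigma_t(\eta)=\eta+t\xi$ and $\sigma_t(\eta')=\eta'+t^p\xi'$.
Then $h=\xi'\eta^p-\xi^p\eta'$ is a constant.
If $\Res(H)=h$, then $H$ involves a tensor monomial having $p$ factors $\eta$ and one factor $\xi'$.
Change the first $\eta$ of this monomial to $\xi$.
Since $\Delta_1(\eta)=\xi$ and $\Delta_1$ kills the other three variables, the new monomial occurs in $\Delta_1(H)$ with the same non-zero coefficient.
Thus $H$ is not a constant.
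\end{example}

\section{Linear Constants}\label{linear}

We write the generic element of $G$ as $\left(\begin{smallmatrix}x_1&y_1\\x_2&y_2\end{smallmatrix}\right)$, so that
$$\OO=K[x_1,y_1,x_2,y_2]/(x_1y_2-x_2y_1-1).$$
Right translation by $u_t$ gives an action of $\Ga$ on $\OO$, with $\sigma_t(x_i)=x_i$ and $\sigma_t(y_i)=y_i+tx_i$.
Left translation, $(gF)(g')=F(g^{-1}g')$, gives a rational action of $G$ which commutes with $\sigma_t$, and $\OO^G=K$.
Put $A=K[x_1,x_2]$ and let $\m=(x_1,x_2)\subset A$.

For a module $W$ we define
$$M(W):=(\OO\otimes W)^\Delta,$$
where $\Ga$ acts on both factors.
This is an $A$-module, and $G$ acts on it through the first factor.
We write $\rho_t$ for the action of $t$ on $W$ alone.
It is given by a matrix of polynomials in $t$, so we may substitute any element of a commutative $K$-algebra for $t$.

Put $s_i=y_i/x_i$ for $i=1,2$.
Then
\begin{equation}\label{slice}
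\OO[x_i^{-1}]=A[x_i^{-1}][s_i],\qquad \sigma_t(s_i)=s_i+t,\qquad s_2-s_1=\frac1{x_1x_2},
\end{equation}
and $s_i$ is transcendental over $A$.
For $w\in W$ let
$$\pi_i(w):=\rho_{-s_i}(w)\in\OO[x_i^{-1}]\otimes W.$$
This is a constant, because $\sigma_t(\pi_i(w))=\rho_t\rho_{-s_i-t}(w)=\pi_i(w)$.

\begin{lemma}\label{local}
Let $W$ be a module with basis $w_1,\dots,w_n$ and let $M=M(W)$.
\begin{enumerate}
\item $M[x_i^{-1}]$ is a free $A[x_i^{-1}]$-module with basis $\pi_i(w_1),\dots,\pi_i(w_n)$.
\item $M=M[x_1^{-1}]\cap M[x_2^{-1}]$. In particular, $\OO^\Delta=A$.
\item $M$ is a finitely generated $A$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $x_i$ is a constant and $\OO$ is a domain, $M[x_i^{-1}]$ is the set of constants in $\OO[x_i^{-1}]\otimes W$.
The matrix $\rho_{-s_i}$ is invertible, so each element of $\OO[x_i^{-1}]\otimes W$ is uniquely a sum $\sum c_j\pi_i(w_j)$ with $c_j\in\OO[x_i^{-1}]$.
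Such a sum is a constant if and only if every $c_j$ is a constant.
By (\ref{slice}) this means that $c_j\in A[x_i^{-1}]$, which proves (1).

The elements $x_1$ and $x_2$ generate the unit ideal of $\OO$, and so $\OO=\OO[x_1^{-1}]\cap\OO[x_2^{-1}]$.
Tensoring with $W$ and taking constants gives the first claim of (2).
For $W=K$ it gives $\OO^\Delta=A[x_1^{-1}]\cap A[x_2^{-1}]=A$.

Let $e$ bound the degrees of the entries of $\rho_t$.
By (\ref{slice}) we have $\rho_{-s_2}=\rho_{-s_1}\rho_{-1/(x_1x_2)}$.
Thus each $\pi_2(w_k)$ is a combination of the $\pi_1(w_j)$ with coefficients in $x_1^{-e}A[x_2^{-1}]$.
By (1), an element of $M$ is therefore a combination of the $\pi_1(w_j)$ whose coefficients lie in
$$A[x_1^{-1}]\cap x_1^{-e}A[x_2^{-1}]=x_1^{-e}A.$$
So $M$ is a submodule of a finitely generated module over the Noetherian ring $A$.
\end{proof}

\begin{proposition}\label{free}
Let $W$ be a module of dimension $n$.
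Then $M=M(W)$ is a free $A$-module of rank $n$.
\end{proposition}

\begin{proof}
Suppose that $x_1m=x_2m'$ with $m,m'\in M$.
Then $m/x_2=m'/x_1$ lies in $M$ by Lemma~\ref{local}(2), and so $m\in x_2M$.
Hence $x_1$ is not a zero divisor on $M/x_2M$.
Thus $M/x_2M$ embeds in its localization at $x_1$, which is free of rank $n$ over $K[x_1^{\pm1}]$.
It follows that $M/x_2M$ is a finitely generated torsion-free $K[x_1]$-module of rank $n$, and so is free.
Therefore $\dim_K M/\m M=n$.

By Nakayama's Lemma, $M_\m$ is generated by $n$ elements.
Since it has rank $n$ over the domain $A_\m$, these elements form a basis.
At every other prime of $A$ one of the $x_i$ is invertible, and $M$ is free there by Lemma~\ref{local}(1).
So $M$ is projective.
Finally, finitely generated projective modules over $K[x_1,x_2]$ are free, by a theorem of Seshadri \cite{S1}.
\end{proof}

\section{A Basis for the Multi-linear Constants}\label{basis}

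The following lemma lets us recognize a basis after inverting $x_1$ and $x_2$ separately.

\begin{lemma}\label{compare}
Let $P$ be a finitely generated projective $A$-module and let $\varphi:P\to M(W)$ be $A$-linear.
If $\varphi$ becomes bijective on inverting $x_1$, and also on inverting $x_2$, then $\varphi$ is bijective.
\end{lemma}

\begin{proof}
Since $P$ is a summand of a free module, it embeds in $P[(x_1x_2)^{-1}]$ and $P=P[x_1^{-1}]\cap P[x_2^{-1}]$.
In particular $\varphi$ is injective.
An element of $M(W)$ has a preimage in $P[x_1^{-1}]$ and a preimage in $P[x_2^{-1}]$.
These agree in $P[(x_1x_2)^{-1}]$, where $\varphi$ is injective, and so they lie in $P$.
\end{proof}

Now let $W=R_1$ and fix an $A$-basis $E_1,\dots,E_n$ of $M(W)$.
We extend $\Res$ to an $\OO$-linear map $\OO\otimes W^{\otimes d}\to\OO\otimes R_d$.

\begin{proposition}\label{products}
Let $d\ge1$.
\begin{enumerate}
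\item The products $E_{j_1}\otimes\dots\otimes E_{j_d}$, formed over $\OO$, are an $A$-basis of $M(W^{\otimes d})$.
\item Restitution maps $M(W^{\otimes d})$ onto $M(R_d)$.
The monomials of degree $d$ in $E_1,\dots,E_n$ are an $A$-basis of $M(R_d)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Products of constants are constants, so multiplication gives $A$-linear maps
$$M(W)\otimes_A\dots\otimes_AM(W)\to M(W^{\otimes d}),\qquad \operatorname{Sym}_A^dM(W)\to M(R_d).$$
Both domains are free by Proposition~\ref{free}.
Tensor powers and symmetric powers commute with localization.
Since $\rho_t$ is multiplicative,
\begin{align*}
\pi_i(w_1)\otimes\dots\otimes\pi_i(w_d)&=\pi_i(w_1\otimes\dots\otimes w_d),\\
\pi_i(w_1)\cdots\pi_i(w_d)&=\pi_i(w_1\cdots w_d)
\end{align*}
for all $w_1,\dots,w_d\in W$.
By Lemma~\ref{local}(1), each of the two maps therefore takes a basis to a basis once $x_i$ is inverted.
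By Lemma~\ref{compare} both maps are bijective.
Since $\Res(E_{j_1}\otimes\dots\otimes E_{j_d})=E_{j_1}\cdots E_{j_d}$, restitution is onto.
\end{proof}

\begin{example}\label{block}
Let $p>0$ and let $f$ be a monic additive polynomial of degree $q$.
Let $W$ have basis $\xi,\eta$, with $\sigma_t(\xi)=\xi$ and $\sigma_t(\eta)=\eta+f(t)\xi$.
Then $M(W)$ contains $\xi$ and the two elements $m_i=x_i^q\bigl(\eta-f(y_i/x_i)\xi\bigr)$.
They satisfy
$$x_2^qm_1-x_1^qm_2=\phi\,\xi,\qquad\text{where }\phi=(x_1x_2)^qf\bigl(1/(x_1x_2)\bigr)\in A.$$
Since $\phi$ has constant term $1$, the elements $x_1^q,x_2^q,\phi$ generate the unit ideal of $A$.
So three generators subject to this one relation define a projective module, which is $M(W)$ by Lemma~\ref{compare}.
\end{example}

\section{Proof of the Main Theorem}\label{proof}

Let
$$S=(\OO\otimes R)^\Delta=\bigoplus_{d\ge0}M(R_d).$$
By Lemma~\ref{local}(2) and Proposition~\ref{products}(2),
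$$S=K[x_1,x_2,E_1,\dots,E_n]$$
is a polynomial ring in $n+2$ variables.
The group $G$ acts rationally on $\OO\otimes R$ through the first factor.
This action commutes with $\sigma_t$, so it preserves $S$, and
$$S^G=(\OO^G\otimes R)^\Delta=R^\Delta.$$
Since $G$ is reductive, $R^\Delta$ is finitely generated by Theorem~\ref{nagata}.
Together with Remark~\ref{closure}, this proves Theorem~\ref{main}.\qed

\begin{corollary}
For every module $Y$, the $R^\Delta$-module $(R\otimes Y)^\Delta$ is finitely generated.
\end{corollary}

\begin{proof}
The constants of $\operatorname{Sym}(R_1\oplus Y)$ form a finitely generated algebra, graded by the degree in $Y$.
Its components of degrees $0$ and $1$ are $R^\Delta$ and $(R\otimes Y)^\Delta$.
\end{proof}

\section{Weights and Lead Forms}\label{weights}

In this section we prove Theorem~\ref{lead}.
The weights we construct play the part which the monodromy filtration of a nilpotent operator \cite[\S1.6]{D} plays in characteristic $0$.

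We regard $F\in S$ as a polynomial map $G\to R$.
To say that $F$ is a constant is to say that $F(gu_t)=\rho_{-t}F(g)$.
Define an algebra homomorphism
$$\ev:S\to K[z^{\pm1}]\otimes R,\qquad \ev(F)=F(\tau_z).$$
It sends $x_1$ to $z$ and $x_2$ to $0$, and its extension to $S[x_1^{-1}]$ sends $\pi_1(h)$ to $h$ for $h\in R$.
By Lemma~\ref{local}(1) the kernel of this extension is $x_2S[x_1^{-1}]$.
Hence the kernel of $\ev$ is $x_2S$.
Since $\tau_\lambda^{-1}\tau_z=\tau_{z/\lambda}$ and $u_{-t}\tau_z=\tau_zu_{-t/z^2}$, we have
\begin{equation}\label{borel}
\ev(\tau_\lambda F)(z)=\ev(F)(z/\lambda),\qquad \ev(u_tF)=\sum_i t^iz^{-2i}\Delta_i\ev(F),
\end{equation}
where $\Delta_i$ acts on the factor $R$.

\begin{proof}[Proof of Theorem~\ref{lead}(1)]
The image $N=\ev(M(R_1))$ is a free $K[z]$-module of rank $n$ which spans $K[z^{\pm1}]\otimes R_1$ over $K[z^{\pm1}]$.
By the first formula of (\ref{borel}), $N$ is graded by the degree in $z$.
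So it has a homogeneous basis $z^{-\omega_1}\xi_1,\dots,z^{-\omega_n}\xi_n$, where $\xi_1,\dots,\xi_n$ is a basis of $R_1$.
These are our variables and weights.

By the second formula of (\ref{borel}), $z^{-2i}\Delta_iN\subseteq N$.
This says that $\xi_k$ occurs in $\Delta_i(\xi_j)$ only if $\omega_k\ge\omega_j+2i$.
Since $\sigma_t$ is multiplicative, $\Delta_i$ raises weights by at least $2i$ on all of $R$.

By Proposition~\ref{products},
\begin{equation}\label{image}
\ev(S)=K[z,z^{-\omega_1}\xi_1,\dots,z^{-\omega_n}\xi_n].
\end{equation}
Thus $S/\m S\cong\ev(S)/z\ev(S)$ is a polynomial ring, which we identify with $R$ by sending the class of $z^{-\omega_j}\xi_j$ to $\xi_j$.
The ideal $\m S$ is $G$-stable, so $G$ acts on this ring, preserving degrees.
By (\ref{borel}), $\tau_\lambda$ multiplies $\xi_j$ by $\lambda^{\omega_j}$ and $u_t$ acts as $\sigma_t^0$.
\end{proof}

We write $R^0$ for $R$ with this action of $G$.

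\begin{proof}[Proof of Theorem~\ref{lead}(2) and (3)]
Let $B=\oplus_{j\ge0}\m^jS$ be the Rees algebra, which is finitely generated.
Since $S$ is free over $A$, there is an equivariant surjection
$$B\longrightarrow\bigoplus_{j\ge0}\m^jS/\m^{j+1}S\cong A\otimes R^0.$$
Setting $(x_1,x_2)=(1,0)$ gives Roberts' isomorphism
$$\theta:(A\otimes R^0)^G\longrightarrow R^{\Delta^0}.$$
Indeed, the $G$-invariants of $\OO\otimes R^0$ are the maps $g\mapsto gv$ with $v\in R^0$, and such a map lies in $A\otimes R^0$ exactly when every $u_t$ fixes $v$.
We obtain a homomorphism $\psi:B^G\to R^{\Delta^0}$, and we claim that its image is $L$.

Let $h\in(\m^jS)^G\subseteq R^\Delta$, and write $h=\sum_kx_1^{j-k}x_2^kF_k$ with $F_k\in S$.
Then $h=\ev(h)=z^j\ev(F_0)$.
By (\ref{image}), every monomial of $h$ has weight at least $j$.
The image of $h$ under $\psi$ is the class of $F_0$ modulo $\m S$, and this is the component $h_j$ of $h$ of weight $j$.
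So the image is either zero or the lead form of $h$.
Conversely, given $0\ne h\in R^\Delta$, choose $j$ maximal with $h\in\m^jS$.
The class of $h$ in $\m^jS/\m^{j+1}S$ is a non-zero invariant and $\theta$ is injective, so $h_j\ne0$.
This proves the claim.

By Theorem~\ref{nagata}, the algebras $B^G$ and $R^{\Delta^0}$ are finitely generated, and each element of $R^{\Delta^0}$ has a power in $\psi(B^G)=L$.
Hence $L$ is finitely generated, and $R^{\Delta^0}$ is integral, and therefore finite, over $L$.
\end{proof}

Choose finitely many homogeneous constants whose lead forms generate $L$.
They behave like a SAGBI basis.
Given $0\ne h\in R_d^\Delta$, we may subtract a polynomial in these constants which has degree $d$ and the same lead form as $h$.
The difference is zero or has a lead form of greater weight.
Only finitely many weights occur in $R_d$, so repeating this step expresses $h$ as a polynomial in the chosen constants.

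\begin{example}
The powers in Theorem~\ref{lead}(3) are needed.
Take two modules as in Example~\ref{block}, with bases $\xi_1,\eta_1$ and $\xi_2,\eta_2$ and with polynomials $t^p$ and $t^p+t$.
In that example $\ev(m_1)=z^q\eta$ and $\ev(m_2)=-z^{-q}\xi$, so here $\xi_i$ has weight $p$ and $\eta_i$ has weight $-p$.
The element $v=\xi_1\eta_2-\xi_2\eta_1$ lies in $R^{\Delta^0}$, but $\sigma_t(v)=v+t\xi_1\xi_2$.
The only monomial of the same bidegree and greater weight is the constant $\xi_1\xi_2$, so $v\notin L$.
However, $v^p$ is the lead form of the constant $v^p-\xi_1^{p-1}\xi_2^p\eta_1$.
\end{example}

\section{The Representation Graph}\label{graph}

We now give a condition under which no powers are needed for the multi-linear constants, and we count these constants by paths as in \cite{W}.

Let $\nabla(h)$ be the space of polynomials of degree at most $h$ in a variable $u$.
We let $t$ act by $u\mapsto u+t$, and we give $u^j$ the weight $h-2j$.
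This is the module of binary forms of degree $h$.

Let $W$ be a module with a weighted basis for which each $\Delta_i$ raises weights by at least $2i$; Theorem~\ref{lead} provides such a basis.
Write $W^0$ for the same space with the action $\sigma_t^0$.
We say that $W^0$ has \emph{layers} $n_1,\dots,n_r$ if it has a chain of submodules, each spanned by vectors homogeneous for the weight, whose successive quotients are isomorphic to $\nabla(n_1),\dots,\nabla(n_r)$ with their weights.
This holds if $W^0$ is a $G$-module with a good filtration in the sense of \cite[II.4]{J}.

Given the layers, we define a directed graph $\Gamma$.
Its vertices are the pairs $(h,d)$ of non-negative integers.
For each $j$ with $1\le j\le r$ and each $b$ with $0\le b\le\min(h,n_j)$ there is an edge from $(h,d)$ to $(h+n_j-2b,d+1)$.
Let $\Path_d$ be the set of paths of length $d$ starting at $(0,0)$.
The case $r=1$, $n_1=2$ gives the paths used in \cite{W}.

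\begin{lemma}\label{tensor}
If $W^0$ has layers $n_1,\dots,n_r$, then $(W^0)^{\otimes d}$ has one layer $h$ for each path in $\Path_d$ ending at $(h,d)$.
\end{lemma}

\begin{proof}
Identify $\nabla(h)\otimes\nabla(k)$ with the polynomials in $u$ and $v$ of degree at most $h$ in $u$ and at most $k$ in $v$.
Filter this space by the power of $u-v$ which divides a polynomial.
Dividing by $(u-v)^b$ and then putting $v=u$ identifies the $b$-th quotient with $\nabla(h+k-2b)$, for $0\le b\le\min(h,k)$.
The lemma follows by induction on $d$.
\end{proof}

The next lemma is an elementary case of the vanishing of cohomology for good filtrations.
We give $t$ the weight $-2$, and we call $c(t)\in X^0[t]$ a \emph{cocycle} if $c(s+t)=c(s)+\sigma_s^0c(t)$.

\begin{lemma}\label{cocycle}
Suppose that $X^0$ has layers.
\begin{enumerate}
\item Every cocycle which is homogeneous of weight $\mu\ge0$ has the form $\sigma_t^0v-v$ with $v\in X^0$ of weight $\mu$.
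\item The constants of $X^0$ have a basis consisting of one vector of weight $h$ for each layer $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $X^0=\nabla(h)$, whose constants are the multiples of $1$.
A cocycle is a polynomial $c(u,t)$ with $c(u,s+t)=c(u,s)+c(u+s,t)$.
Put $v(s)=c(0,s)$.
Setting $u=0$ gives $c(s,t)=v(s+t)-v(s)$.
If $c\ne0$ has weight $\mu\ge0$, then $v$ is homogeneous of degree $(h-\mu)/2\le h$.
So $v(u)\in\nabla(h)$ and it has weight $\mu$.

In general let $Y$ be the last proper term of the chain, with $X^0/Y\cong\nabla(h)$, and use induction on the number of layers.
By the case just treated, we may subtract some $\sigma_t^0v-v$ from a given cocycle to make it lie in $Y[t]$.
This gives (1).
For (2), lift $1\in\nabla(h)$ to a vector $v$ of weight $h$.
Then $\sigma_t^0v-v$ is a cocycle in $Y[t]$ of weight $h\ge0$.
By (1) we may correct $v$ by an element of $Y$ of weight $h$ to make it a constant.
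\end{proof}

\begin{theorem}\label{paths}
Suppose that $W=R_1$ and that $W^0$ has layers $n_1,\dots,n_r$.
Then the lead forms of the constants of $W^{\otimes d}$ span the constants of $(W^0)^{\otimes d}$, and
$$\dim\,(W^{\otimes d})^\Delta=\#\Path_d.$$
If $d!\ne0$ in $K$, then the lead forms of the elements of $R_d^\Delta$ span $R_d^{\Delta^0}$.
\end{theorem}

\begin{proof}
Put $X=W^{\otimes d}$.
The lead form of a constant of $X$ is a constant of $X^0$.
By Lemmas~\ref{tensor} and \ref{cocycle}, the constants of $X^0$ have a basis of $\#\Path_d$ vectors, each homogeneous of non-negative weight.

Let $v\neq0$ be a constant of $X^0$ of weight $\mu\ge0$, and let $H\in X$ have lead form $v$.
If $c(t)=\sigma_tH-H$ is not zero, then its lead form $c'$ has weight $\mu'>\mu$.
Taking the part of weight $\mu'$ in the identity $c(s+t)=c(s)+\sigma_sc(t)$ shows that $c'$ is a cocycle.
By Lemma~\ref{cocycle}, $c'=\sigma_t^0v'-v'$ with $v'$ of weight $\mu'$.
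Replacing $H$ by $H-v'$ keeps the lead form $v$ and either makes $c$ zero or increases $\mu'$.
The weights in $X[t]$ are bounded above, so after finitely many steps $H$ is a constant.
A subspace has the same dimension as the span of its lead forms, and so the first statement follows.

Finally, let $d!\ne0$ and let $0\neq f\in R_d^{\Delta^0}$ be homogeneous for the weight.
Then $\Pol(f)$ is a constant of $X^0$, so it is the lead form of a constant $H$ of $X$.
Since restitution preserves weights, $\Res(H)/d!$ is a constant with lead form $f$.
\end{proof}

\begin{example}
Let $p$ be odd and adjoin to $\nabla(p)$ a constant $e$ of weight $0$.
Change the action on the one basis vector $u^p$ by putting $\sigma_t(u^p)=u^p+t^p+te$.
The resulting module $W$ has $W^0=\nabla(p)\oplus\nabla(0)$.
These two modules are not isomorphic, since $\Delta_1$ has rank $p$ and $\Delta_1^0$ has rank $p-1$.
Nevertheless they have the same number of multi-linear constants in every degree.
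\end{example}

\section{Larger Groups}\label{larger}

The Main Theorem extends to other groups and to some non-linear actions.
The deduction uses standard arguments, for which see \cite{G}.

\begin{corollary}\label{groups}
Let $H$ be a linear algebraic group over $K$ whose unipotent radical has dimension at most one.
\begin{enumerate}
\item $K[V]^H$ is finitely generated for every finite dimensional rational representation $V$ of $H$.
\item If $H$ is a closed subgroup of a reductive group $Q$, then $C^H$ is finitely generated for every finitely generated commutative $K$-algebra $C$ on which $Q$ acts rationally.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $U$ be the unipotent radical.
Since $H/U$ is reductive, Theorem~\ref{nagata} reduces both statements to the case $H=U\cong\Ga$.
Then (1) is the Main Theorem.

For (2), embed $Q$ in $\GL_m$ and put $D=K[\GL_m]$.
The algebra $D^U$ of invariants for right translation is obtained from the invariants of the linear action on $m\times m$ matrices by inverting the determinant.
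So $D^U$ is finitely generated by (1).
The variety $\GL_m/Q$ is affine \cite{Ri}.
Hence $D$ is flat over $D^Q$, and the map $(g,q)\mapsto(g,gq)$ gives $D\otimes_{D^Q}D\cong D\otimes K[Q]$.
Taking $U$-invariants in the second factor gives
$$D\otimes_{D^Q}D^U\cong D\otimes K[Q]^U.$$
The left side is a finitely generated $K$-algebra, and $K[Q]^U$ is a quotient of the right side.
Thus $K[Q]^U$ is finitely generated.
Finally $C^U\cong(K[Q]^U\otimes C)^Q$, which is finitely generated by Theorem~\ref{nagata}.
\end{proof}

The bound on the dimension cannot be raised to three.
Mukai \cite{Mu} found a representation of $\Ga^3$ over the complex numbers whose invariants are not finitely generated, and Totaro \cite{T} found such representations over arbitrary fields.
Our argument uses the dimension of the group in Proposition~\ref{free}.
For $\Ga^k\subset\SL_2^k$ the ring $A$ has $2k$ variables, and when $k\ge2$ the module of linear constants need not be projective.
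We therefore prove nothing about $\Ga^2$.
For recent work on that group over the complex numbers see \cite{X}.

\end{document}
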